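# The Gabor density condition is generically sufficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gröchenig and Stöckler showed that the necessary condition $\alpha\beta<1$ for a Gabor frame is sufficient for totally positive windows of finite type at least two, and asked for which other windows this happens. We show that sufficiency is the rule. For *every* continuous window that is nonzero on $(0,L)$ and zero elsewhere, the frame set contains an open dense subset of $\{\alpha<L,\ \alpha\beta<1\}$. If the window is piecewise analytic, for example a B-spline, all exceptions lie on an explicit countable family of curves. For the hat function we decide the frame property of every rectangular lattice of irrational density. Finally, the Schwartz windows whose frame set is exactly $\{\alpha\beta<1\}$ form a dense $G_\delta$ set.

## 1. Introduction

For $g\in L^2(\mathbb R)$ and $\alpha,\beta>0$ let
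$$\mathcal G(g,\alpha,\beta)=\{e^{2\pi i\beta lt}g(t-\alpha k):k,l\in\mathbb Z\}.$$
The *frame set* $\mathcal F(g)$ is the set of $(\alpha,\beta)$ for which this system is a frame for $L^2(\mathbb R)$. A frame must have $\alpha\beta\le1$. If $g$ lies in the Feichtinger algebra $M^1$, it must have $\alpha\beta<1$ [BHW]. Gröchenig and Stöckler [GS] proved that $\mathcal F(g)=\{\alpha\beta<1\}$ for totally positive $g$ of finite type at least two. They asked when, in general, the density condition is sufficient [GS, §3.1].

### Previous results

The theorem of [GS] was extended to totally positive functions of Gaussian type in [GRS], and recently to all continuous integrable totally positive functions in [DGLST]. Frame sets are also known, completely or up to rational densities, for certain rational functions [BKL], polynomial multiples of Gaussians [FP, L2], the indicator of an interval [DS], and the Haar function [DZ].

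The closest result to ours is due to Belov and Kulikov [BK]. They treat windows that are nonzero on $(0,L)$, zero elsewhere, and satisfy an additional genericity condition. These windows give frames whenever $\alpha<L$ and $\alpha\beta<1$ is irrational. Their condition holds almost surely for certain random windows, and for some explicit ones.

The best-known open case is that of the B-splines $B_N=\chi_{[0,1]}^{*N}$, $N\ge2$; see [C]. Gröchenig [G] conjectured that
$$\mathcal F(B_N)=\{\alpha\beta<1,\ \alpha<N,\ \beta\notin\{2,3,\dots\}\}.\tag{1}$$
Lemvig and Nielsen [LN] disproved this, and further counterexamples followed (see [L1]), all with rational $\alpha\beta$. Positive results cover particular regions (see [AFKO]), and for $N=2$ the hyperbolas $\alpha\beta=1/q$ were recently settled [HL, SF]. To my knowledge, it was not known for any $N\ge2$ whether $\mathcal F(B_N)$ is even dense in the region (1).

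### New results

A *window of length $L$* is a continuous function $g:\mathbb R\to\mathbb C$ that vanishes outside $(0,L)$. Let $\alpha_g$ be the supremum of those $\alpha\in[0,L)$ for which $g$ has no zero in $(0,\alpha]\cup[L-\alpha,L)$. Put
$$\mathcal R(g)=\{(\alpha,\beta):\ 0<\alpha<\alpha_g,\ \ 0<\alpha\beta<1\}.$$
In the main case, where $g$ has no zero in $(0,L)$, we have $\alpha_g=L$. The condition $\alpha<L$ is necessary for a frame.

**Theorem A.** *For every window $g$ of length $L$, the frame set contains an open dense subset of $\mathcal R(g)$. In particular, if $g$ has no zero in $(0,L)$, the closure of $\mathcal F(g)$ in $(0,\infty)^2$ is $\{\alpha\le L,\ \alpha\beta\le1\}$.*

No smoothness, symmetry, positivity or genericity is assumed.

**Theorem B.** *Let $g$ be a window of length $L$ that is real analytic outside a closed set $\Sigma\supset\{0,L\}$. If $(\alpha,\beta)\in\mathcal R(g)$ and*
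$$m\alpha+n/\beta\notin\Sigma-\Sigma\qquad\text{for all }(m,n)\in\mathbb Z^2\setminus\{(0,0)\},\tag{2}$$
*then $\mathcal G(g,\alpha,\beta)$ is a frame. If $\Sigma$ is countable, this covers all of $\mathcal R(g)$ outside countably many curves.*

The frames obtained in Theorems A and B have bounded, compactly supported dual windows.

Theorem B applies to the Hann and Blackman windows and to all $B_N$, $N\ge 2$. For example, $\mathcal G(B_N,\alpha,\beta)$ is a frame whenever $\alpha<N$, $\alpha\beta<1$, and $1,\alpha,1/\beta$ are linearly independent over $\mathbb Q$. So **conjecture (1) holds up to a set of measure zero, for every $N\ge2$.** For the hat function it holds at every irrational density.

**Theorem C.** *Let $\alpha\beta$ be irrational.*

1. *$\mathcal G(B_2,\alpha,\beta)$ is a frame if and only if $\alpha\beta<1$, $\alpha<2$ and $\beta\notin\{2,3,\dots\}$.*
2. *If $N\ge2$, $\beta\ge1$ and $\alpha\beta<1/2$, then $\mathcal G(B_N,\alpha,\beta)$ is a frame if and only if $\beta\notin\{2,3,\dots\}$.*

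The last theorem concerns the class of windows with maximal frame set, about which [GS] asked.

**Theorem D.** *In the complex Schwartz space $\mathcal S(\mathbb R)$, and also in $M^1(\mathbb R)$, the functions with $\mathcal F(g)=\{\alpha\beta<1\}$ form a dense $G_\delta$ set.*

### Limits of the results

Zeros of $g$ cannot be ignored in Theorem A. If $g(t_0)=0$ and $\alpha\ge\max(t_0,L-t_0)$, then $g$ vanishes on $t_0+\alpha\mathbb Z$, and no $\beta$ gives a frame. Exceptional curves of both kinds in (2) occur for B-splines: the rational hyperbolic segments of [LN], and the lines $\beta=2,3,\dots$.

I do not prove that the open set in Theorem A has full measure for every continuous window. For B-splines, I leave open the classification at rational densities and, when $N\ge3$, the irrational densities covered by neither Theorem B nor Theorem C.

### Method

As in [GS], we invert finite sections of the pre-Gramian matrix. Irrational rotations enter as they do in [DS, BKL, BK]. The new step is to study *all* solutions of the pre-Gramian recurrence, with no growth condition. At irrational density their dimension does not depend on the phase. The endpoint of the support forces one coordinate of every solution to vanish on an interval of phases, and a continuation argument spreads this to all phases.

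## 2. The pre-Gramian as a recurrence

Let $g$ be a window of length $L$, and write $\gamma=1/\beta$. We consider points $p=(x,\alpha,\gamma)$ with $x\in\mathbb R$ and $0<\alpha<\min(\gamma,\alpha_g)$. Put
$$y_j=x+\alpha j,\qquad \ell_{jk}(p)=y_j-\gamma k,\qquad P(p)=\big(g(\ell_{jk}(p))\big)_{j,k\in\mathbb Z}.$$
We use two standard facts ([RS]; [GS, Theorem 3 and Lemma 5 of the arXiv version]).

* **(F1)** $\mathcal G(g,\alpha,\beta)$ is a frame if and only if $P(x,\alpha,\gamma)$ is bounded above and below on $\ell^2$, uniformly in $x$. The upper bound is automatic here.
* **(F2)** Suppose there are finitely many bounded measurable functions $\sigma_j$ with $\sum_j\sigma_j(x)g(x+\alpha j-\gamma k)=\delta_{k0}$ for all $k$ and all $x\in[0,\alpha)$. Then $\mathcal G(g,\alpha,\beta)$ is a frame with a bounded, compactly supported dual window.

Let $K(p)$ be the space of all $c\in\mathbb C^{\mathbb Z}$ with $P(p)c=0$. Replacing $x$ by $x+\alpha$ renumbers the rows and leaves $K$ unchanged. Replacing $x$ by $x-m\gamma$ replaces each solution $(c_k)$ by $(c_{k+m})$. We call this *covariance*.

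Row $j$ *involves* column $k$ if $0<\ell_{jk}(p)<L$. Since $\alpha<L$, the columns involved in an interval of rows $J=[j_1,j_2]$ form the interval
$$C_J(p)=\{k:\ y_{j_1}-L<\gamma k<y_{j_2}\}.$$
Let $P_J(p)$ be the submatrix with rows $J$ and columns $C_J(p)$.

Call $J$ *stable at $p$* if neither $y_{j_1}-L$ nor $y_{j_2}$ lies in $\gamma\mathbb Z$. In that case $C_J$ is constant near $p$. Since $\alpha<\gamma$, any $J$ can be made stable by adding at most one row at each end.

Fix an integer $d>L/\gamma$.

**Lemma 1.** (a) *An element of $K(p)$, or of $\ker P_J(p)$, that vanishes at $d$ consecutive indices is zero.*

(b) *For each $k$, the equation of some row involving $k$ implies $|c_k|\le A\max_{1\le i\le d}|c_{k-i}|$. The same holds with $c_{k+i}$ in place of $c_{k-i}$. The constant $A$ is independent of $k$ and $x$, and locally uniform in $(\alpha,\gamma)$.*

*Proof.* The first row $j$ involving $k$ has $0<\ell_{jk}\le\alpha$, so $g(\ell_{jk})\ne0$. It involves no column beyond $k$, because $\alpha<\gamma$. Hence it determines $c_k$ from the preceding $d$ entries.

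If $k-d$ and $k$ belong to $C_J$, then $j\in J$. Indeed, every row involving $k-d$ precedes $j$, and no row involving $k$ does. Using the last row involving $k$ gives the same conclusions in the other direction. This proves (a).

For (b), fix $\varepsilon>0$ with $\alpha+\varepsilon<\min(\gamma,\alpha_g)$ and use a row with $\varepsilon\le\ell_{jk}\le\alpha+\varepsilon$. There $|g(\ell_{jk})|$ is bounded below. The other direction is symmetric. ∎

Lemma 1 gives a compactness principle.

> $(*)$ Let $p_n\to p$. Let $J_n$ be intervals, possibly equal to $\mathbb Z$, such that each integer lies in $J_n$ for all large $n$. If $\dim\ker P_{J_n}(p_n)\ge s$ for all $n$, then $\dim K(p)\ge s$.

To see this, use (a) to choose, for each large $n$, $s$ solutions whose restrictions to $\{1,\dots,d\}$ are orthonormal. By (b), each fixed coordinate stays bounded. A diagonal subsequence converges to $s$ independent elements of $K(p)$.

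**Lemma 2.** *Let $\alpha_0/\gamma_0$ be irrational. Then $r=r(\alpha_0,\gamma_0):=\dim K(x,\alpha_0,\gamma_0)$ does not depend on $x$. There are an integer $M$ and a neighbourhood $\Omega$ of $(\alpha_0,\gamma_0)$ such that, for $p\in\mathbb R\times\Omega$ and $|J|\ge M$, the restriction map $K(p)\to\ker P_J(p)$ is injective and $\dim\ker P_J(p)\le r$. In particular, this map is bijective whenever $\dim K(p)=r$.*

*Proof.* The set of $x$ with $\dim K(x,\alpha_0,\gamma_0)\ge s$ is closed by $(*)$. It is invariant under the dense group $\alpha_0\mathbb Z+\gamma_0\mathbb Z$. So it is empty or all of $\mathbb R$.

Injectivity follows from Lemma 1(a) once $|C_J|\ge d$. If the dimension bound failed, there would be $(\alpha_n,\gamma_n)\to(\alpha_0,\gamma_0)$, phases $x_n$, and intervals with $|J_n|\to\infty$ whose kernels have dimension greater than $r$. By covariance we may centre $J_n$ at $0$ and take $x_n\in[0,\gamma_n]$. A convergent subsequence contradicts $(*)$. ∎

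**Lemma 3.** *If $K(x,\alpha,\gamma)=0$ for all $x$, then $\mathcal G(g,\alpha,\beta)$ is a frame with a bounded, compactly supported dual window.*

*Proof.* Fix $x_0$. By $(*)$ there is a stable $J$, with $0\in C_J$, such that $P_J$ is injective at $x_0$. Near $x_0$ it has a continuous left inverse. The row of this inverse indexed by $0$ gives the identity in (F2) near $x_0$. Now cover $[0,\alpha]$ by finitely many such neighbourhoods. ∎

**Lemma 4.** *If $\alpha/\gamma$ is irrational and $L\le\alpha+\gamma$, then $r(\alpha,\gamma)=0$.*

*Proof.* At $x=0$, rows $j\le0$ involve only columns $k<0$, and rows $j\ge1$ involve only columns $k\ge0$. So both halves of a solution are solutions. They vanish by Lemma 1(a). ∎

## 3. The continuation argument

**Proposition 5.** *Let $\Omega$ be a single point or an open disc, with closure in $\{0<\alpha<\min(\gamma,\alpha_g),\ \alpha+\gamma<L\}$. Put $X=(-L,L)\times\Omega$, with its relative topology. Let $\Sigma\supset\{0,L\}$ be a closed subset of $\mathbb R$. Assume the following.*

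* **(H1)** *There are $r$ and $M$ such that, for all $p\in X$ and $|J|\ge M$, we have $\dim K(p)=r$ and the restriction $K(p)\to\ker P_J(p)$ is bijective.*
* **(H2)** *Let $V\subset X$ be open and connected. Let $F$ be a polynomial in finitely many functions $g\circ\ell_{jk}$, each with $\ell_{jk}(V)\cap\Sigma=\emptyset$. If $F$ vanishes on a nonempty open subset of $V$, then it vanishes on $V$.*
* **(H3)** *For finite $I\subset\mathbb Z^2$, let $X_I$ be the set of $p\in X$ such that $\ell_{jk}(p)\in\Sigma$ for at most one $(j,k)\in I$. Then $X_I$ is connected, is dense in $X$, and meets $\{x=0\}$.*

*Then $r=0$.*

*Proof.* Suppose $r\ge1$, and put
$$Z=\{p\in X:\ c_0=0\text{ for every }c\in K(p)\}.$$
We show that $Z=X$. By covariance, every coordinate of every solution then vanishes, which is a contradiction.

Choose $M_1\ge M$ so that every row involving column $0$ somewhere in $X$ has $|j|\le M_1-M$. Let $I$ be the finite set of pairs $(j,k)$ with $|j|\le M_1$ and $\ell_{jk}(X)\cap[0,L]\ne\emptyset$. All other entries of these rows vanish on $X$. The set $X_I$ is open.

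*Step 1: equations for $Z$.* Let $J$ be stable at $p_0$, with $|J|\ge M$ and $0\in C_J$. By (H1), a point near $p_0$ lies in $Z$ exactly when $P_J$, with column $0$ deleted, still has an $r$-dimensional kernel. This means that all minors of order $|C_J|-r$ of the smaller matrix vanish. So $Z$ is closed. Near $p_0$ it is defined by polynomials in the entries of the rows $J$, *for any such choice of $J$*.

*Step 2: the interior of $Z$ meets $X_I$.* Take $p_0\in X_I$ with $x=0$. Since $\ell_{00}(p_0)=0\in\Sigma$, all other forms indexed by $I$ avoid $\Sigma$ on a small ball $V$ about $p_0$ in $X$. In particular, $J=[-M,-1]$ is stable. The set $C=C_J$ is constant on $V$, and its largest element is $-1$.

Let $Q(p)$ be the submatrix with rows $[-M,0]$ and columns $C$. For $p\in V$ with $x<0$ we have $Q(p)=P_{[-M,0]}(p)$, so its minors of order $|C|-r+1$ vanish. The entry $(0,0)$ does not occur in $Q$. By (H2), these minors vanish on all of $V$.

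Thus $\dim\ker Q(p)\ge r$ on $V$. Since $\ker Q(p)\subset\ker P_J(p)$, the two kernels are equal.

Now let $p\in V$ with $x>0$, and let $c\in K(p)$. Then $c|_C\in\ker Q(p)$, so the equation of row $0$ reduces to $c_0\,g(x)=0$. As $g(x)\ne0$, we get $p\in Z$.

*Step 3: $X_I\cap\operatorname{int}Z$ is closed in $X_I$.* Let $p_0\in X_I$ lie in the closure of $\operatorname{int}Z$. Among the rows $|j|\le M_1$, at most one, say $j_0$, contains a form indexed by $I$ whose value at $p_0$ is in $\Sigma$.

Because $L>2\alpha$, at least two rows involve column $0$. Choose one of them, $j_*\ne j_0$. Let $J$ consist of $M$ consecutive rows starting at $j_*$ and running away from $j_0$. All forms indexed by $I$ in these rows avoid $\Sigma$ on a ball $V$ about $p_0$, and in particular $J$ is stable.

The minors of Step 1 vanish on a nonempty open subset of $V$. By (H2) they vanish on $V$, so $p_0\in\operatorname{int}Z$.

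Since $X_I$ is connected, $X_I\subset Z$. Since $X_I$ is dense and $Z$ is closed, $Z=X$. ∎

**Proof of Theorem B.** As $0\in\Sigma-\Sigma$, condition (2) implies that $\alpha/\gamma$ is irrational. By Lemmas 3 and 4, it suffices to prove $r(\alpha,\gamma)=0$ when $L>\alpha+\gamma$.

Apply Proposition 5 with $\Omega=\{(\alpha,\gamma)\}$. Lemma 2 gives (H1). The identity theorem for analytic functions of $x$ gives (H2). By (2), two different forms $\ell_{jk}$ never take values in $\Sigma$ at the same point. So $X_I=X$, and (H3) holds. ∎

## 4. Arbitrary continuous windows

For Theorem A we let $\alpha$ and $\gamma$ vary as well as $x$. The forms $\ell_{jk}$ on $\mathbb R^3$ are pairwise linearly independent. We show that a polynomial identity among the functions $g\circ\ell_{jk}$ then forces analyticity. The averaging in Step 2 below is a classical device from the regularity theory of functional equations; see [J].

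**Lemma 6.** *Let $\ell_1,\dots,\ell_n$ be nonzero, pairwise independent linear forms on $\mathbb R^3$, and let $V\subset\mathbb R^3$ be open. Let $g_i$ be continuous on $\ell_i(V)$, and put $u_i=g_i\circ\ell_i$ and $u=(u_1,\dots,u_n)$. Let $F(p,y)$ be a polynomial in $y\in\mathbb C^n$ whose coefficients are real analytic on $V$. Suppose that on $V$*
$$F(p,u(p))=0,\qquad a_i(p):=\partial_{y_i}F(p,u(p))\ne0\quad(1\le i\le n).$$
*Then each $g_i$ is real analytic on $\ell_i(V)$.*

*Proof.* For $n=1$ this is the implicit function theorem, so let $n\ge2$. Choose vectors $v_{im}$, $1\le i,m\le n$, with $\ell_i(v_{im})=1$ for all $m$ and $\ell_m(v_{im})=0$ for $m\ne i$. Choose $w$ with $\ell_i(w)\ne0$ for all $i$.

*Step 1: the $g_i$ are $C^1$.* Let $p$ range over a compact ball in $V$. All constants are uniform in $p$. For small $\rho$ put
$$\omega(\rho)=\rho+\max_i\sup_{|q-p|\le\rho}|u_i(q)-u_i(p)|.$$
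By Taylor's formula there is an affine function $A_p$ with
$$\Big|\sum_m a_m(p)u_m(q)+A_p(q)\Big|\le C\omega(\rho)^2\qquad(|q-p|\le\rho).$$
Apply, in the variable $q$, the product of the $n$ difference operators with steps $hv_{i1},\dots,hv_{in}$. It annihilates $A_p$ and every $u_m$ with $m\ne i$. So, for a small fixed $c>0$, all $n$-th differences of $g_i$ within $[\ell_i(p)-c\rho,\ \ell_i(p)+c\rho]$ are $O(\omega(\rho)^2)$.

Whitney's theorem [DL, Ch. 6] states that a continuous function on an interval, whose $n$-th differences there are at most $\varepsilon$, is within $C_n\varepsilon$ of a polynomial of degree less than $n$. We obtain such a polynomial $T_\rho$ with
$$|g_i-T_\rho|\le C\omega(\rho)^2\quad\text{on }[\ell_i(p)-c\rho,\ \ell_i(p)+c\rho].\tag{3}$$
The oscillation of $T_\rho$ there is $O(\omega(\rho))$, so Markov's inequality gives $|T_\rho'|\le C\omega(\rho)/\rho$. Hence, for all sufficiently small $\kappa$,
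$$\omega(\kappa\rho)\le C_1\kappa\,\omega(\rho)+C_1\omega(\rho)^2,$$
with $C_1$ independent of $\kappa$.

Fix $\kappa$ with $2C_1\kappa\le\kappa^{2/3}$. By uniform continuity, choose $\rho_0$ with $\omega(\rho_0)\le\kappa$. Then $\omega(\kappa\rho)\le\kappa^{2/3}\omega(\rho)$ for $\rho\le\rho_0$. So $\omega(\rho)=O(\rho^{2/3})$, and the error in (3) is $O(\rho^{4/3})$.

By Markov's inequality, the $m$-th derivative of $T_\rho-T_{\rho/2}$ at $t=\ell_i(p)$ is $O(\rho^{4/3-m})$. Sum over dyadic scales. We find that $T_\rho'(t)=\lambda(t)+O(\rho^{1/3})$ for some $\lambda(t)$, and that $T^{(m)}_\rho(t)=O(\rho^{4/3-m})$ for $m\ge2$. Therefore
$$g_i(t+s)=g_i(t)+\lambda(t)s+O(|s|^{4/3})$$
uniformly in $t$. The difference quotients converge uniformly, so $g_i\in C^1$.

*Step 2: the $g_i$ are $C^\infty$.* Suppose they are all $C^m$, with $m\ge1$. Apply $\partial_w^m$ to the identity and divide by $a_i\ell_i(w)^m$. This gives
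$$g_i^{(m)}(\ell_i(p))=R(p)+\sum_{i'\ne i}b_{i'}(p)\,g_{i'}^{(m)}(\ell_{i'}(p)),\qquad R,\ b_{i'}\in C^1.$$
Use linear coordinates $(t,s)\in\mathbb R\times\mathbb R^2$ with $t=\ell_i$. Integrate in $s$ against a smooth bump of small support and integral one.

Each $\ell_{i'}$ has the form $\lambda t+\mu\cdot s$ with $\mu\ne0$. Translating $s$ by $-\lambda t\mu/|\mu|^2$ removes $t$ from the argument of $g_{i'}^{(m)}$. So each integral is $C^1$ in $t$, and $g_i\in C^{m+1}$.

*Step 3: analyticity.* Apply $\partial_{v_{i1}}\cdots\partial_{v_{in}}$ to the identity. The only term containing a derivative of order $n$ of some $g_m$ is $a_i\,g_i^{(n)}\circ\ell_i$. So $g_i^{(n)}(\ell_i(p))$ is an analytic function of $p$ and of the values $g_m^{(\nu)}(\ell_m(p))$ with $\nu<n$.

On a line $p_0+sw$, these $n$ equations form an analytic system of ordinary differential equations, solved for the highest derivatives. Its solutions are analytic. ∎

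**Lemma 7.** *Let $g$ be any window of length $L$, and let $U$ be the largest open set on which $g$ is real analytic. Then $\Sigma=\partial U\cup\{0,L\}$ is closed and nowhere dense, and (H2) holds whenever $\Omega$ is a disc.*

*Proof.* The boundary of an open set is closed and nowhere dense. Let $V$ be as in (H2). Each interval $\ell_{jk}(V)$ that occurs lies either in $U$ or in $\mathbb R\setminus\overline U$. Absorb the functions $g\circ\ell_{jk}$ of the first kind into the coefficients, and call those of the second kind $u_1,\dots,u_n$. The given function becomes $F(p,u(p))$, where $F(p,y)$ is a polynomial in $y$ with coefficients analytic on $V$.

It suffices to prove the following claim: if some coefficient of such an $F$ is not identically zero, then $F(p,u(p))\neq0$ on an open dense subset of $V$.

We use induction on the degree in $y$. Degree zero is the identity theorem. For positive degree, discard the variables that do not occur in $F$. By induction, all the remaining derivatives $\partial_{y_i}F(p,u(p))$ are nonzero on an open dense set. If $F(p,u(p))$ vanished on a nonempty open set, Lemma 6 would make $g$ analytic on an interval outside $U$. This is impossible. ∎

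**Proof of Theorem A.** Suppose $\alpha/\gamma$ is irrational and $r(\alpha,\gamma)=0$. By Lemmas 2 and 3, a whole neighbourhood of $(\alpha,\gamma)$ gives frames. So it suffices to show that such points are dense.

Suppose a nonempty open set $\Omega_0$ of parameters contains none. Among its points of irrational ratio, choose one where $r$ is minimal. Then $r\ge1$, and $L>\alpha+\gamma$ there by Lemma 4. Let $\Omega\subset\Omega_0$ be a small disc about this point.

By Lemma 2, $\dim K\le r$ on $\mathbb R\times\Omega$. By minimality, $\dim K\ge r$ at points of irrational ratio, and hence everywhere by $(*)$. Thus (H1) holds. Lemma 7 supplies $\Sigma$ and (H2).

For (H3), let $\ell,\ell'$ be independent linear forms and let $E=\{\ell\in\Sigma,\ \ell'\in\Sigma\}$. Take linear coordinates whose first two members are $\ell$ and $\ell'$, and consider an open box. The complement of $E$ in the box is the union of the slices $\{\ell=s\}$ and $\{\ell'=s'\}$ with $s,s'\notin\Sigma$. It is dense. It is connected because each slice of the first kind meets each slice of the second kind.

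By chaining boxes, we see that removing $E$ from a connected open set leaves a connected, open, dense subset. The set $X_I$ arises from $X$ by finitely many such removals. Finally, every $\ell_{jk}$ other than $\ell_{00}$ is nonconstant on $\{0\}\times\Omega$, so $X_I$ meets that set.

Proposition 5 now gives $r=0$, a contradiction. ∎

## 5. B-splines: proof of Theorem C

Put $\theta=\alpha\beta$ and $b=\beta$. After a dilation and multiplication by a constant, the parameters $(\alpha,\gamma)$ become $(\theta,1)$ and the window becomes
$$g(t)=\sum_{i=0}^N(-1)^i\binom Ni(t-ib)_+^{N-1},\qquad L=Nb.$$
We have $g(L-t)=g(t)$. We write $y_j=x+\theta j$, and abbreviate $K(x,\theta,1)$ and $P(x,\theta,1)$ to $K(x)$ and $P(x)$.

We first record that
$$\sum_kc_k\,g(\cdot-k)\equiv0\ \text{ has a nonzero solution }c\quad\Longleftrightarrow\quad b\in\{2,3,\dots\}.\tag{4}$$
Indeed, the solutions form a finite-dimensional shift-invariant space. If it is nonzero, it contains a sequence $c_k=e^{wk}$ with $w\in\mathbb C$. By Fourier series, such a sequence is a solution exactly when the Laplace transform of $g$ vanishes on $w+2\pi i\mathbb Z$. That transform is a multiple of $((1-e^{-bs})/s)^N$, whose zero set is $(2\pi i/b)\mathbb Z\setminus\{0\}$. This proves (4).

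If $b\in\{2,3,\dots\}$, long truncations of $c_k=e^{2\pi ik/b}$ violate (F1). So the conditions in Theorem C are necessary, as is well known. We now prove sufficiency.

### 5.1. The case $N=2$, $b<3/2$

Here $g(t)=(b-|t-b|)_+$. For each $k$ choose a row with
$$s:=|y_j-k-b|\le\theta/2<\min(1/2,b).$$
These rows are distinct and form a tridiagonal matrix. Its diagonal entry exceeds the sum of the other entries in the row by
$$(b-s)-(b-1+s)_+-(b-1-s)_+\ \ge\ \min(b-s,\ 1-2s,\ 2-b-s).$$
This is bounded below by a positive constant.

After division by the diagonal, the matrix is $I+E$, where $E$ is tridiagonal with absolute row sums at most some $q<1$. Then $\|E^m\|_{\ell^2\to\ell^2}\le(2m+1)q^m$. The Neumann series converges uniformly in $x$, and (F1) applies.

### 5.2. The remaining cases

Assume now that
$$\text{(I)}\ \ N=2,\ b\ge3/2,\ \theta<1,\qquad\text{or}\qquad\text{(II)}\ \ N\ge2,\ b\ge1,\ \theta<1/2.$$
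Suppose $r=r(\theta,1)\ge1$. We will construct a nonzero solution of (4). Together with Lemma 3, this proves the theorem.

Let $g_t^\pm(u)$ be the polynomial that equals $g(t+u)$ for small $\pm u>0$. Define matrices over the field $\mathbb C(u)$ by
$$P(x^\pm)=\big(g^\pm_{y_j-k}(u)\big)_{j,k}.$$
Both specialize to $P(x)$ at $u=0$. A row now *involves* a column if the corresponding entry is nonzero.

Every finite section of $P(x^\pm)$ equals the corresponding section of $P(x+u)$ for small $\pm u>0$. So every section with at least $M$ consecutive rows has an $r$-dimensional kernel over $\mathbb C(u)$. As in Lemma 1, a solution is determined by $d$ consecutive entries. The restriction maps between these kernels are therefore bijective, which gives:

> $(**)$ A rational solution of at least $M$ consecutive rows of $P(x^\pm)$ extends uniquely to a rational solution of all rows.

**Step 1. If $d$ consecutive entries of a rational solution are polynomials of degree at most $n$, then all its entries are.**

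By symmetry it suffices to move to the right. Suppose $c_k$ is the first entry to the right of the given ones that is not a polynomial. Let $j$ be the first row involving $k$, and let $t=y_j-k$. Then $t\in[0,\theta)$ for $x^+$, and $t\in(0,\theta]$ for $x^-$. The coefficient of $c_k$ in this row is $(t+u)^{N-1}$. So $c_k$ has its only pole at $u=-t$.

In case (II), row $j+1$ also involves no column beyond $k$. Its coefficient of $c_k$ is $(t+\theta+u)^{N-1}$, which is nonzero at $u=-t$. This excludes the pole.

In case (I), the pole is simple, and we normalize its residue to be $1$. Put $t_m=t-m(1-\theta)$. Let $s\ge0$ be maximal such that row $j+m$ involves column $k+m$ for all $m\le s$. At $u=-t$ the entries have the following signs:

* the entry $(j+m,k+m)$ equals $t_m-t<0$, for $1\le m\le s$;
* an entry $g^\pm_\tau(-t)$ with $\tau>t$ equals $\tau-t$, $2b-\tau+t$ or $0$. It is nonnegative, and it is positive if $\tau<2b$.

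Thus $c_{k+m}$ has at most a simple pole at $-t$ for $m\le s$. Its residue $\rho_m$ satisfies
$$(t-t_m)\rho_m=\sum_{i=1}^m g^\pm_{t_m+i}(-t)\,\rho_{m-i},\qquad\rho_0=1.$$
So $\rho_0,\dots,\rho_s>0$.

Row $j+s+1$ involves no column beyond $k+s$. Its entry in column $k+s$ has $\tau=t_s+\theta$. We have $t<\tau<2b$, because $t_s\ge0$ and $t\le\theta$, and at least one of these inequalities is strict. So the left side of this row's equation has a positive residue at $-t$. This is a contradiction.

All entries are therefore polynomials. Their degrees do not increase, because the coefficient $(t+u)^{N-1}$ has maximal degree in its row.

**Step 2. Solutions of minimal degree.**

Clearing denominators and using Step 1, we obtain nonzero polynomial solutions of bounded degree. Let $n$ be the least possible degree, over all $x$ and both signs. Let $V(x^\pm)$ be the complex vector space of polynomial solutions of $P(x^\pm)c=0$ of degree at most $n$. Evaluation at $u=0$ maps $V(x^\pm)$ into $K(x)$. This map is injective, since otherwise we could divide a solution by $u$ and lower its degree.

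We claim that $V(x^-)=V(x^+)$.

Call row $j$ *exceptional* if $y_j-ib\in\mathbb Z$ for some $i\in\{0,\dots,N\}$. Since $\theta$ is irrational, each $i$ gives at most one such row, which we call $j_i$. The matrices $P(x^+)$ and $P(x^-)$ agree in all other rows.

Let $c\in V(x^-)$. Apply $(**)$ and Step 1 to a block of rows before, and to a block after, all the exceptional ones. We get $c',c''\in V(x^+)$ that agree with $c$ far to the left and far to the right, respectively. By Lemma 1(a), $c'(0)=c(0)=c''(0)$. Hence $c'=c''$.

So $e=c'-c$ is finitely supported and satisfies the equations of all non-exceptional rows. Step 3 shows that $e=0$. The same argument works with the signs exchanged, and the claim follows.

**Step 3. $e=0$.**

Suppose not. Take the coefficients of the highest power of $u$ occurring in $e$, and then their real or imaginary parts. This gives a nonzero, finitely supported real sequence $\varepsilon$ with
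$$\sum_k\varepsilon_k\,g^{(N-1)}(y_j-k)=0\qquad\text{for all non-exceptional }j.\tag{5}$$
Let $k_-$ and $k_+$ be the first and last indices in its support. If $y_j$ lies in
$$(k_-,\,k_-+1)\qquad\text{or}\qquad(k_++L-1,\,k_++L),\tag{6}$$
then the sum in (5) has exactly one nonzero term. So all these rows are exceptional.

*Case (II).* The first interval in (6) contains two consecutive points $y_j$. The indices $i$ for which $j_i$ exists are those with $x-ib\in\mathbb Z+\theta\mathbb Z$. They form an arithmetic progression, along which $j_i$ is an affine function of $i$. Since two of the $j_i$ are consecutive, the exceptional rows form a block of at most $N+1$ consecutive integers.

By (6), one exceptional row has $y_j\le k_-+\theta$, and another has $y_j\ge k_++L-\theta$. Hence
$$N\theta\ge L-2\theta\ge N-2\theta.$$
This gives $\theta\ge N/(N+2)\ge1/2$, a contradiction.

*Case (I).* Put $D(y)=\sum_{k\le y}\varepsilon_k$ and $z_j=y_j-b$. Equation (5) becomes
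$$D(z_j)=\tfrac12\big(D(z_j-b)+D(z_j+b)\big).\tag{7}$$
The function $D$ is constant on each *cell* $(m,m+1)$. It equals $0$ to the left of $k_-$ and a constant $D_\infty$ to the right of $k_+$.

Choose rows $j'<j''$ with $y_{j'}$ and $y_{j''}$ in the two intervals (6). Then $j'\in\{j_1,j_2\}$ and $j''\in\{j_0,j_1\}$. If one of them is $j_1$, then all three $j_i$ exist and $j_0+j_2=2j_1$. In every case $j_2\le j'<j''\le j_0$. Therefore
$$z_{j_2}\le z_{j'}<k_-+1-b<k_-,\qquad z_{j_0}>k_+.\tag{8}$$

Since $D$ is not constant, we may change the sign of $\varepsilon$ so that $\min D<D_\infty$. Consider the rightmost cell on which $D$ is minimal. It contains some $z_j$. This row is exceptional, since otherwise (7) would give a minimizing cell further to the right. It is not $j_1$, because $z_{j_1}\in\mathbb Z$. It is not $j_0$, because $D(z_{j_0})=D_\infty$. So it is $j_2$, and $\min D=0$.

The cell $(k_--1,k_-)$ is then minimizing too, so $z_{j_2}>k_--1$. With (8) we obtain
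$$k_--1<z_{j'}<k_-+1-b.$$
Thus $b<2$ and $z_{j'}\notin\mathbb Z$. It follows that $j'=j_2$, that is, $z_{j'}-b\in\mathbb Z$. This forces $z_{j'}=k_--2+b$. The upper bound on $z_{j'}$ now gives $b<3/2$, a contradiction.

**Step 4. Conclusion.**

For a block $B$ of at least $d$ consecutive indices, put
$$W_B(x)=\{(c_k(T-x))_{k\in B}:\ c\in V(x^\pm)\}\subset\mathbb C[T]^B.$$
By Step 2, the sign does not matter. By $(**)$ and Step 1, $W_B(x)$ consists of the tuples of degree at most $n$ that extend to a rational solution of a fixed, sufficiently long, finite block of rows.

Written in the variable $T=x+u$, these finitely many equations are the same for $x^+$ as for all points slightly to the right of $x$. They are the same for $x^-$ as for all points slightly to the left. So $W_B(x)$ is locally constant, and hence independent of $x$. In particular it is nonzero.

Since $V((x+\theta)^+)=V(x^+)$, the space $W_B$ is invariant under $T\mapsto T-\theta$. If $n\ge1$, subtract from a tuple of degree $n$ its translate. The result is a nonzero tuple of degree $n-1$. By Step 1, this contradicts the minimality of $n$.

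So $n=0$. As $B$ was arbitrary, $V(x^\pm)$ is a nonzero space of numerical sequences that does not depend on $x$. Its elements lie in every $K(x)$, so they solve (4). ∎

## 6. Typical windows: proof of Theorem D

Feichtinger and Kaiblinger [FK] proved that the set of triples $(g,\alpha,\beta)\in M^1\times(0,\infty)^2$ giving frames is open. So, for each compact $E\subset\{\alpha\beta<1\}$, the set
$$\mathcal U_E=\{g:E\subset\mathcal F(g)\}$$
is open in $M^1$ and in $\mathcal S$. We show that it is dense. The theorem then follows from Baire's theorem, by exhausting $\{\alpha\beta<1\}$ with compact sets.

Let $g_0\in C_c^\infty$. Such functions are dense in both spaces. In the coordinates $(\alpha,\gamma)$, let $\Omega$ be an open neighbourhood of $E$ with compact closure in $\{0<\alpha<\gamma\}$. After a translation, $g_0$ is supported in $(0,L)$, where $L>\sup_\Omega\alpha$.

Since $|C_{[1,m]}(p)|\le(L+(m-1)\alpha)/\gamma+1$, we can fix $m\ge2$ with
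$$|C_{[1,m]}(p)|\le m-1\qquad\text{for all }p\in\mathbb R\times\Omega.$$
Let $\varphi$ be smooth, positive on $(0,L)$ and zero elsewhere. Let $\Pi$ be the space of complex polynomials of degree at most $m^2$, and put $g_Q=g_0+\varphi Q$ for $Q\in\Pi$. We prove that $g_Q\in\mathcal U_E$ for almost every $Q$. Taking $Q$ small then gives density.

We use the following dimension count.

> $(\dagger)$ Let $Y$ be a manifold of real dimension less than $2\nu$. Let $\Phi:\Pi\times Y\to\mathbb C^\nu$ be smooth, and affine and surjective in $Q$ for each $y\in Y$. Then for almost every $Q$, the function $\Phi(Q,\cdot)$ has no zero.

Indeed, $\Phi^{-1}(0)$ is a manifold of dimension less than $\dim_{\mathbb R}\Pi$, so its projection to $\Pi$ is a null set. Below, projective spaces are handled in their affine charts.

With $\nu=1$ and $Y=(0,L)$, we see that almost every $g_Q$ has no zero in $(0,L)$. Section 2 applies to these windows.

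For such a window and $0\ne c\in K(p)$, *every row involves a column $k$ with $c_k\ne0$*. Otherwise, for some $j$, the parts of $c$ supported on $\{k:\ell_{jk}\le0\}$ and on $\{k:\ell_{jk}\ge L\}$ would add up to $c$. No row involves both sets, so both parts would be solutions. They would vanish by Lemma 1(a).

*Case 1: $\alpha/\gamma$ is not a fraction with denominator less than $m$.* Then the numbers $\ell_{jk}(p)$ with $1\le j\le m$ are distinct.

For a block $B$ of $m-1$ consecutive integers, let $Y_B$ be the set of $(p,[c])\in(\mathbb R\times\Omega)\times\mathbb P(\mathbb C^B)$ such that:

* the numbers $\ell_{jk}(p)$, for $1\le j\le m$ and $k\in B$, are distinct;
* each of the rows $1,\dots,m$ involves some $k\in B$ with $c_k\ne0$.

This is an open set of real dimension $3+2(m-2)<2m$. By Lagrange interpolation, the map
$$Q\mapsto\Big(\sum_{k\in B}c_k\,g_Q(\ell_{jk}(p))\Big)_{j=1}^m\in\mathbb C^m$$
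is surjective at each point of $Y_B$.

Apply $(\dagger)$ to the countably many blocks $B$. A nonzero element of $K(p)$ would give a zero of this map for any $B\supset C_{[1,m]}(p)$. So for almost every $Q$ we have $K(p)=0$ at all points of Case 1. Lemma 3 gives the frame property.

*Case 2: $\alpha/\gamma=s/q$ in lowest terms, with $s<q<m$.* There are finitely many such ratios. Here $P_{j+q,k+s}=P_{jk}$. By Fourier series, $P(p)$ is unitarily equivalent to multiplication by a $q\times s$ matrix that depends continuously on $x$ and on a variable $z$ in the unit circle. The kernel of this matrix corresponds to the elements of $K(p)$ with $c_{k+s}=zc_k$.

By compactness and (F1), it suffices to exclude nonzero solutions of this form. They are described by the parameters
$$(x,\ \gamma,\ z,\ [c_1:\dots:c_s]),$$
which have total real dimension $2s+1<2q$. We restrict to the open set where each of the rows $1,\dots,q$ involves a nonzero $c_k$. The numbers $\ell_{jk}(p)$ with $1\le j\le q$ are distinct, and at most $m^2$ of them lie in $(0,L)$. So the $q$ row equations are surjective in $Q$, and $(\dagger)$ applies with $\nu=q$.

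Thus almost every $g_Q$ gives a frame at every point of $E$. ∎

## References

[AFKO] A. G. D. Atindehou, C. Frederick, Y. B. Kouagou, K. A. Okoudjou, *On the frame set of the second-order B-spline*, Appl. Comput. Harmon. Anal. 62 (2023), 237–250.

[BHW] J. Benedetto, C. Heil, D. Walnut, *Differentiation and the Balian–Low theorem*, J. Fourier Anal. Appl. 1 (1995), 355–402.

[BK] Yu. Belov, A. Kulikov, *Frames for compactly supported functions with irrational density*, arXiv:2512.04594.

[BKL] Yu. Belov, A. Kulikov, Yu. Lyubarskii, *Gabor frames for rational functions*, Invent. Math. 231 (2023), 431–466.

[C] O. Christensen, *Six (seven) problems in frame theory*, in: New Perspectives on Approximation and Sampling Theory, Birkhäuser, 2014.

[DGLST] J. de Dios Pont, K. Gröchenig, L. Liehr, I. Shafkulovska, M. Taylor, *Gabor frames of totally positive functions: a complete characterization*, arXiv:2608.04992.

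[DL] R. DeVore, G. G. Lorentz, *Constructive Approximation*, Springer, 1993.

[DS] X.-R. Dai, Q. Sun, *The abc-problem for Gabor systems*, Mem. Amer. Math. Soc. 244 (2016).

[DZ] X.-R. Dai, M. Zhu, *Frame set for Gabor systems with Haar window*, arXiv:2205.06479.

[FK] H. G. Feichtinger, N. Kaiblinger, *Varying the time-frequency lattice of Gabor frames*, Trans. Amer. Math. Soc. 356 (2004), 2001–2023.

[FP] M. Faulhuber, P. Petersen, *The frame set of the first Hermite function*, arXiv:2609.02610.

[G] K. Gröchenig, *The mystery of Gabor frames*, J. Fourier Anal. Appl. 20 (2014), 865–895.

[GRS] K. Gröchenig, J. L. Romero, J. Stöckler, *Sampling theorems for shift-invariant spaces, Gabor frames, and totally positive functions*, Invent. Math. 211 (2018), 1119–1148.

[GS] K. Gröchenig, J. Stöckler, *Gabor frames and totally positive functions*, Duke Math. J. 162 (2013), 1003–1031; arXiv:1104.4894.

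[HL] M. Hasannasab, J. Lemvig, *The zero set of the Zak transform of B-splines with applications to Gabor frames*, arXiv:2609.13116.

[J] A. Járai, *Regularity Properties of Functional Equations in Several Variables*, Springer, 2005.

[L1] J. Lemvig, *A new family of hyperbolic slits in the Gabor frame set of B-spline generators*, arXiv:2601.07642.

[L2] J. Lemvig, *On the Gabor frame set of polynomial–Gaussian windows*, arXiv:2611.05337.

[LN] J. Lemvig, K. H. Nielsen, *Counterexamples to the B-spline conjecture for Gabor frames*, J. Fourier Anal. Appl. 22 (2016), 1440–1451.

[RS] A. Ron, Z. Shen, *Weyl–Heisenberg frames and Riesz bases in $L_2(\mathbb R^d)$*, Duke Math. J. 89 (1997), 237–282.

[SF] A. Stangl, C. Frederick, *The frameset of the second-order B-spline along $ab=1/q$*, arXiv:2609.00481.
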